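\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\CP{{\mathbf{CP}}^{2}}
\def\CPb{\overline{\mathbf{CP}}^{2}}
\def\CPi{{\mathbf{CP}}^{\infty}}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\TT{\mathbf{T}}
\def\HH{\mathbf{H}}
\def\G{\Gamma}
\def\ve{\varepsilon}
\def\ssw{\mathrm{SW}}
\def\ind{\mathrm{ind}}
\def\su{\mathfrak{su}}
\def\pp{\mathfrak{p}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}

\begin{document}

\title[Monopoles with two spinors]{Monopoles with two spinors and the classification of Seiberg-Witten invariants of 4-manifolds with $b^+=1$}
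\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

How varied can the smooth structures on $\CP\#\,m\CPb$ be? Simon Donaldson found the first exotic one, for $m=9$ \cite{D1}, and Dieter Kotschick found one for $m=8$ \cite{Ko}. After the examples of Jongil Park \cite{P} and of Andras Stipsicz and Zoltan Szabo \cite{SS}, Ronald Fintushel and Ronald Stern used double node neighborhoods to produce infinite families for $m=6,7,8$ \cite{FS2}. Such families were then found for $m=5$ \cite{PSS} and eventually for all $m\ge2$ \cite{AP}; see \cite{Ba} for recent work in signature zero. The families change in character at $m=9$. There, knot surgery on $E(1)$ builds an arbitrary Alexander polynomial into the Seiberg-Witten invariant \cite{FS1}. The manifolds of \cite{FS2}, on the other hand, are told apart by the value of the invariant on a single class. One would like to know whether this is a feature of the constructions or of the manifolds, and more generally which Seiberg-Witten invariants can occur at all.

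For K\"ahler surfaces the answer comes from the Enriques-Kodaira classification \cite{Br,FM}. For symplectic manifolds with $b^+=1$ there is a parallel theory, due to Taubes, Liu, Ohta-Ono, and Li-Liu \cite{T,Liu,OO,LL2}. Both depend on holomorphic curves, and most members of the families above are not symplectic. As far as we know, no structure theorem of this kind has been available for arbitrary smooth manifolds.

In this paper we prove that the Seiberg-Witten invariant of {\em every} smooth $4$-manifold with $b^+=1$ and $H_1=0$ is of rational, elliptic, or general type (Theorem~\ref{main}). When $b^-\le8$ this says that the invariant is either zero or has the form
\[ n\,\exp(K_0)\prod_{i=1}^r\bigl(a_i\exp(e_i)+b_i\exp(-e_i)\bigr)\ -\ (\text{conjugate}), \]
where $K_0^2>0$, and the $e_i$ are classes of square $-1$ orthogonal to each other and to $K_0$. So the basic classes are arranged exactly like those of a blown-up surface of general type, and only the multiplicities can vary in infinitely many ways. When $b^-=9$ there is just one further possibility, the invariant of a knot surgery on $E(1)$. The theorem does not decide whether $\CP$ has an exotic smooth structure; what it leaves open is listed in the last section.

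The main tool is a quadratic relation among Seiberg-Witten invariants. It comes from monopoles with gauge group $SU(2)\times U(1)$ and two spinors, whose moduli space has a circle action with {\em products} of Seiberg-Witten moduli spaces as fixed sets. Using such an action is the idea of Pidstrigach-Tyurin \cite{PT} and Okonek-Teleman \cite{OT}, developed by Feehan and Leness \cite{FL}. That it can constrain the Seiberg-Witten invariants themselves was seen in \cite{MMP,FKLM}, where the constraints are linear. The usual obstacle is the presence of fixed points in the lower Uhlenbeck strata; see \cite[Conjecture 3.1]{FKLM}. We use no gluing theory. Instead we remove the unwanted fixed points by perturbations which do not notice bubbling. We also borrow a device of Zentner \cite{Z} for the central curvature equation, and the finite-dimensional approximation of Bauer and Furuta \cite{BF}.

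\section{Seiberg-Witten invariants, faces, and connections}

\subsection{Seiberg-Witten invariants} Throughout, $X$ is a closed connected oriented smooth $4$-manifold with $H_1(X;\Z)=0$, $b^+=1$ and $b^-=m$. Put $\G=H^2(X;\Z)$. We identify $spin^c$ structures with characteristic classes $K\in\G$. The formal dimension of the moduli space and the complex index of the Dirac operator are
\[ d(K)=\tfrac14(K^2-9+m)\in2\Z,\qquad \ind(K)=1+\tfrac12d(K). \]
Choose a component $\cP$ of the cone of real classes of positive square. Classes in its closure $\overline{\cP}$ are called {\em forward}. Fix a metric, and let $h\in\cP$ be the self-dual harmonic form with $h^2=1$.

We write the Seiberg-Witten equations as
\[ D\phi=0,\qquad G^+-\zeta=q(\phi). \]
Here $G$ is half the curvature of the determinant line, $\zeta$ is a fixed imaginary self-dual form, and $q(\phi)$ is half the traceless part of $\phi\phi^*$. The harmonic part of $G^+-\zeta$ is $-\pi iwh$ for a constant $w$. If $w\ne0$ there are no reducible solutions, and the moduli space defines a class $[\cM^\pm(K)]\in H_{d(K)}(\CPi;\Z)$ which depends only on the sign of $w$. Pairing with $x^{d(K)/2}$, where $x$ is the hyperplane class, gives $\ssw^\pm(K)$; this is $0$ if $d(K)<0$. With a suitable homology orientation, the wall-crossing formula \cite{KM,LL1} and conjugation symmetry say that
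\[ \ssw^+(K)-\ssw^-(K)=1,\qquad \ssw^-(K)=-\ssw^+(-K)\qquad\text{for } d(K)\ge0. \]
So all the information is contained in $f=\ssw^+$, and
\begin{equation}\label{sym} f(K)+f(-K)=1\qquad\text{for } d(K)\ge0. \end{equation}
For $H\in\cP$, the small-perturbation invariant $\ssw_{X,H}(K)$ is $\ssw^\pm(K)$ according to the sign of $K\cdot H$. If $m\le9$ it is independent of $H$; it is then written $\ssw_X$, and the classes in its support are the basic classes.

\subsection{Faces}\label{faces} Let $\cS$ be the support of $f$. It is nonempty by \eqref{sym}. The standard a priori bounds show that only finitely many $K\in\cS$ have $K\cdot h>0$. Let $Q\subset\cP$ be a compact convex set containing $h$, and let $C>0$. Since $H^\perp$ is negative definite for $H\in Q$, only finitely many $K$ with $d(K)\ge0$ satisfy $|K\cdot H|\le C$ for some $H\in Q$. Hence only finitely many $K\in\cS$ satisfy $K\cdot H\ge-C$ for some $H\in Q$. For $H\in\cP$ we may therefore define
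\[ M(H)=\max_{K\in\cS}K\cdot H,\qquad F_H=\{K\in\cS: K\cdot H=M(H)\}. \]
The set $F_H$ is finite, and for $H'$ near $H$ the set $F_{H'}$ is the subset of $F_H$ on which $H'$ is largest.

A {\em face} is a nonempty subset of $\cS$ consisting of the points where some nonzero forward class $U\in\G$ attains its maximum on $\cS$. Each $F_H$ is a face, because $F_H=F_{H'}$ for a nearby rational $H'$.

\subsection{Connections on rank two bundles} Fix $p>4$, so that $W^{1,p}\subset C^0$ compactly. Fix a Hermitian line bundle with connection and with first Chern class $\alpha$. For $\ell\in\Z$ let $E_\ell$ be the Hermitian rank two bundle with this determinant and with $c_2=-\ell$. Connections on $E_\ell$ are of class $W^{1,p}$ and induce the given connection on the determinant. Bundle isomorphisms are unitary and preserve the determinant. We write $\cG$ for the group of $W^{2,p}$ automorphisms, and $F_A$ for the traceless part of the curvature.

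\begin{prop}\label{uhl} Let $A_n$ be connections on $E_\ell$ with $\|F_{A_n}^+\|_{L^p}$ bounded. After passing to a subsequence there are a finite set $\Sigma$, a connection $A$ on some $E_{\ell'}$, and $W^{2,p}_{loc}$ isomorphisms $g_n:E_\ell\to E_{\ell'}$ over $X\setminus\Sigma$, such that $g_nA_n\to A$ weakly in $W^{1,p}_{loc}(X\setminus\Sigma)$. If $\Sigma$ is empty then $\ell'=\ell$, and otherwise $\ell'>\ell$.
\end{prop}

\begin{proof} This is Uhlenbeck's theorem in the form used for nonlocal perturbations in \cite[\S3]{Kr}; we recall the argument. The Chern-Weil formula
\begin{equation}\label{cw} \|F_A^-\|_{L^2}^2-\|F_A^+\|_{L^2}^2=-8\pi^2(\ell+\alpha^2/4) \end{equation}
bounds the energy. Pass to a weak limit of the measures $|F_{A_n}|^2$, and let $\Sigma$ be the set of points whose mass is at least a suitable small constant. Near any other point there are Coulomb gauges whose connection forms $a$ are small in $W^{1,2}$ \cite{U1}. The equations $d^*a=0$ and $d^+a+(a\wedge a)^+=F^+$ then give interior $W^{1,p}$ bounds, and \cite[Theorem A$'$]{W} gives a weak limit on $X\setminus\Sigma$. The limit has finite energy, so it extends over $\Sigma$ in a $W^{1,2}$ Coulomb gauge \cite[Theorem 2.1]{U2}. By the same equations the extension is of class $W^{1,p}$. Finally, the Chern-Weil forms converge as distributions off $\Sigma$, and $F^+_{A_n}$ does not concentrate. So $c_2$ drops strictly if $\Sigma\ne\emptyset$.
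\end{proof}

We also need Donaldson's theorem on orientations (\cite[\S3]{D2}; see also \cite[\S7.1.6]{DK}). The determinant line of $d_A^*\oplus d_A^+$ on $\su(E_\ell)$ has a $\cG$-invariant orientation over the space of connections. A splitting $E_\ell=L'\oplus L''$ singles out such an orientation, by using the homology orientation on the diagonal part and the complex orientation on $\mathrm{Hom}(L'',L')$. For another splitting, in which $c_1(L')$ is changed by $\beta$, the orientation is multiplied by $(-1)^{\beta^2}$.

\section{Monopoles with two spinors}\label{two}

In this section and the next we fix characteristic classes $K_1,K_2$ with $d(K_i)\ge0$, and a class $\alpha\in\G$. Put
\begin{equation}\label{kn} \kappa=\tfrac12\bigl(d(K_1)+d(K_2)\bigr),\qquad \nu=\kappa+\tfrac12\,\alpha\cdot(K_2-K_1). \end{equation}
We assume that $\nu>0$ and that
\begin{equation}\label{neg} (2\alpha+K_2-K_1)\cdot h<-2M(h). \end{equation}

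\subsection{The equations} Let $W_1$ and $W_2$ be the $spin^c$ structures with classes $K_1-2\alpha$ and $K_2$, each with a fixed connection. Clifford multiplication identifies $\Lambda^+\otimes\su(E_\ell)$ and $i\Lambda^+$ with spaces of Hermitian endomorphisms of $W_i^+\otimes E_\ell$. Let $\mu(\psi)$ and $\mu'(\psi)$ be the orthogonal projections of $\psi\psi^*$ to these two spaces.

For $\ell\ge0$, let $\cC_\ell$ be the space of configurations $c=(A,b,\psi_1,\psi_2,z)$ of class $W^{1,p}$. Here $A$ is a connection on $E_\ell$, $b$ is a coclosed imaginary $1$-form which is added to the connection on $W_1$, $\psi_i$ is a section of $W_i^+\otimes E_\ell$, and $z\in\C$. We call $\ell$ the {\em level}. Given $\tau>0$ and an integer $N\ge1$, define
\begin{multline*} \Phi(c)=\bigl(D_{A,b}\psi_1,\ \ D_A\psi_2,\ \ F_A^+-\mu(\psi_1)-\mu(\psi_2),\\ d^+b-\pi ih-\tau\mu'(\psi_1),\ \ z^N,\ \ 0,\ \ 0\bigr). \end{multline*}
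The first four components are $L^p$ sections, and the last two lie in $\C^\kappa$ and $\C^{\nu-1}$. Denote the target by $\cE_\ell$; in forming norms we regard the last three components as constant functions. The last two will cut down the moduli space once $\Phi$ is perturbed. The role of $z$ is explained in \S\ref{removing}.

The torus $\TT=\{(\lambda,\omega)\}=S^1\times S^1$ acts by multiplying $\psi_1$ by $\lambda$ and $\psi_2$ by $\omega$. It acts in the same way on the two spinor components of $\cE_\ell$, by $\lambda\omega$ on $\C^\kappa$, and by $\lambda\omega^{-1}$ on $\C^{\nu-1}$. Then $\Phi$ is equivariant for $\cG\times\TT$.

Let $\cC_\ell^*$ be the open set where neither $\psi_1$ nor $\psi_2$ is identically zero. The group $\cG\times\{(\lambda,1)\}$ acts freely on it, and the quotient $\cB_\ell$ is a Banach manifold. The element $(-1,-1,-1)$ of $\cG\times\TT$ acts trivially on $\cC_\ell$ and $\cE_\ell$. So the circle $S=\{\omega\}/\pm1$ acts on $\cB_\ell$, and $\Phi$ defines an $S$-equivariant Fredholm section of a bundle over $\cB_\ell$.

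The two curvature equations have real indices $-2\alpha^2-8\ell-6$ and $-2$. The two Dirac operators have total complex index
\[ \ind(K_1)+\ind(K_1-2\alpha)+\ind(K_2+2\alpha)+\ind(K_2)+2\ell=4+\kappa+\nu+\alpha^2+2\ell. \]
After subtracting $2\kappa+2(\nu-1)$ for the last two components, we get
\begin{equation}\label{index} \text{index of $\Phi$ on $\cB_\ell$}=2-4\ell. \end{equation}

\subsection{Compactness} The central equation is included because of the following fact of linear algebra.

\begin{lem}\label{proper} There is a constant $c_0>0$ such that $|\mu(\psi)|\ge c_0|\psi|^2$ and
\[ |\mu(\psi_1)+\mu(\psi_2)|+|\mu'(\psi_1)|\ge c_0\bigl(|\psi_1|^2+|\psi_2|^2\bigr). \]
\end{lem}

\begin{proof} Using the Pauli matrices $\sigma_j$, regard $\mu(\psi)$, for $\psi\in\C^2\otimes\C^2$, as the real $3\times3$ matrix with entries $\langle(\sigma_j\otimes\sigma_k)\psi,\psi\rangle$. Unitary changes of basis act on it through $SO(3)\times SO(3)$ and preserve its determinant. In suitable bases $\psi=s\,v_1\otimes w_1+t\,v_2\otimes w_2$ with $s,t\ge0$. The matrix is then $\mathrm{diag}(2st,-2st,s^2+t^2)$, and $|\mu'(\psi)|$ is proportional to $|s^2-t^2|$. This proves the first inequality, and shows that $\det\mu(\psi)\le0$ always.

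If $\psi_1\ne0$ and $\mu'(\psi_1)=0$, then $\det(-\mu(\psi_1))>0$, so $-\mu(\psi_1)$ cannot equal $\mu(\psi_2)$. Thus the left side of the second inequality vanishes only at the origin, and the inequality follows by homogeneity.
\end{proof}

Write $\psi=(\psi_1,\psi_2)$. We say that $c_n$ {\em converges ideally} to $c$ if the following hold: the connections converge as in Proposition~\ref{uhl}; $g_n\psi_n\to\psi$ in $L^2(X)$ and weakly in $W^{1,p}_{loc}(X\setminus\Sigma)$; $b_n\to b$ weakly in $W^{1,p}$; and $z_n\to z$. In this case $g_n\Phi(c_n)\to\Phi(c)$ weakly in $L^p_{loc}(X\setminus\Sigma)$. The set $\Sigma$ is not recorded in the limit. Let
\[ \cK_C=\Bigl\{c\in\coprod_{\ell\ge0}\cC_\ell:\ \|\Phi(c)\|_{L^\infty}\le C\Bigr\}. \]

\begin{prop}\label{compact} The set $\cK_C$ meets only finitely many levels, and $\|F_A\|_{L^2}$ is bounded on it. Every sequence in $\cK_C$ has a subsequence which converges ideally to a point of $\cK_C$.
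\end{prop}

\begin{proof} Let $c\in\cK_C$ and $y=|\psi|^2$. By the curvature equations and Lemma~\ref{proper}, the zeroth order term of the Weitzenb\"ock formula, paired with $\psi$, is at least
\[ |\mu(\psi_1)+\mu(\psi_2)|^2+\tau|\mu'(\psi_1)|^2-C'y\ \ge\ c_1y^2-C'y, \]
where $c_1>0$ and $C'$ do not depend on $c$ or $\ell$. Pair the weak form of that formula with $y^j\psi$, where $j\ge1$. Since $|D\psi|\le C$,
\[ \int\tfrac j2y^{j-1}|dy|^2+y^j(c_1y^2-C'y)\ \le\ \int C^2y^j+Cj\,y^{j-1/2}|dy|. \]
The last term is at most $\frac j2y^{j-1}|dy|^2+\frac j2C^2y^j$. Hence $y$ is bounded in $L^{j+2}$ for every $j$. In particular $F_A^+$ and $d^+b$ are bounded in $L^p$, and $b$ is bounded in $W^{1,p}$. Now \eqref{cw} bounds $\ell$ and the energy.

Given a sequence, apply Proposition~\ref{uhl}. The Dirac equation bounds $g_n\psi_n$ in $W^{1,p}_{loc}(X\setminus\Sigma)$, so a subsequence converges weakly there. It converges in $L^2(X)$ because of the $L^{2p}$ bound. The limit $\psi$ is in $L^{2p}$ and has $|D\psi|\le C$ off $\Sigma$. Points have zero capacity, so this holds distributionally on $X$, and $\psi\in W^{1,p}$.
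\end{proof}

\begin{lem}\label{wall} If $\tau$ is small enough, every zero of $\Phi$, on every level, lies in $\cC_\ell^*$.
\end{lem}

\begin{proof} Since $d^+b$ is orthogonal to $h$, a zero of $\Phi$ satisfies $\pi\|h\|_{L^2}\le\tau\|\mu'(\psi_1)\|_{L^2}$. So $\psi_1\ne0$. If $\psi_2=0$, the integrated Weitzenb\"ock formula gives $\int|\mu(\psi_1)|^2\le C'\int|\psi_1|^2$, with $C'$ independent of $\tau$ and $\ell$. By Lemma~\ref{proper} this bounds $\|\mu'(\psi_1)\|_{L^2}$ independently of $\tau$, which is a contradiction for small $\tau$.
\end{proof}

\subsection{The fixed loci}\label{fixed} Suppose that $\omega\ne\pm1$ fixes a point of $\cB_\ell$. Then some $A$-parallel automorphism has $\psi_1$ and $\psi_2$ as eigensections, and has eigenvalue $\omega^{-1}$ on $\psi_2$. So $A$ preserves a splitting $E_\ell=L'\oplus L''$, with $\psi_1$ in $W_1^+\otimes L'$. We say that the configuration has {\em type I} if $\psi_2$ lies in $W_2^+\otimes L'$, and {\em type II} if it lies in $W_2^+\otimes L''$. In either case the point is fixed by all of $S$. Thus $S$ acts freely away from its fixed points.

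Write $c_1(L')=\alpha+\beta$. Then the level is
\[ \ell(\beta)=\beta^2+\alpha\cdot\beta. \]
The configurations with a given type and a given $\beta$ form a {\em locus}; we allow the spinors to vanish. On a locus, $\psi_1$ and $\psi_2$ are spinors $\phi_1$ and $\phi_2$ for the $spin^c$ structures
\[ K'=K_1+2\beta,\qquad K''=\begin{cases}K_2+2\alpha+2\beta&\text{(type I)}\\ K_2-2\beta&\text{(type II).}\end{cases} \]

Leave out $z$ for the moment. Put the connection on $L'$ in Coulomb gauge relative to a smooth one. A locus $R$ is then described by a Banach space $\HH$ of quadruples $(a,b,\phi_1,\phi_2)$, where $a$ and $b$ are coclosed $1$-forms. The constant diagonal gauge transformations, together with $\lambda$, form a torus which multiplies $\phi_1$ and $\phi_2$ by independent scalars. So the part of $R$ in $\cB_\ell$ is homotopy equivalent to $\CPi\times\CPi$. Let $x_1$ and $x_2$ be the hyperplane classes.

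The map $\Phi$ restricts to a map $\Phi_R$ from $\HH$ to the part of $\cE_\ell$ fixed by the stabilizer. This part consists of two self-dual forms, two negative spinors, and either $\C^{\nu-1}$ (type I) or $\C^\kappa$ (type II). In type II, the Euler class of $\C^\kappa$ is $(x_1+x_2)^\kappa$. The zero set of $\Phi_R$ is compact and, by Lemma~\ref{wall}, it defines a class $[R]\in H_*(\CPi\times\CPi;\Z)$.

\begin{lem}\label{class} Let $\tau$ be small and generic. If $R$ has type I then $[R]=0$. If $R$ has type II then, up to a sign independent of $\beta$,
\[ [R]=(x_1+x_2)^\kappa\cap\bigl([\cM^+(K_1+2\beta)]\times[\cM^+(K_2-2\beta)]\bigr). \]
\end{lem}

\begin{proof} Put $\theta=1$ in type I and $\theta=-1$ in type II. Write $F_A=\mathrm{diag}(\varphi,-\varphi)$ and $q_i=q(\phi_i)$. The curvature equations become
\[ \varphi^+=q_1+\theta q_2,\qquad d^+b-\pi ih=\tau q_1. \]
The harmonic part of $\varphi$ is $-\pi i(\alpha+2\beta)$. So on a solution, the harmonic part of $q_i$ is $\eta_i=-\pi iw_ih$, where
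\[ w_1=1/\tau,\qquad w_2=\theta\bigl((\alpha+2\beta)\cdot h-1/\tau\bigr). \]
For $\tau$ outside a countable set, $w_2\ne0$ for all $\beta$.

Up to fixed forms, the half-curvatures of $K'$ and $K''$ are $G_1=\varphi+db$ and $G_2=\theta\varphi$. So the curvature equations are the case $s=1$ of
\begin{align*} G_1^+-\zeta_1&=(1+\tau)q_1+s\theta q_2+(1-s)\theta\eta_2,\\ G_2^+-\zeta_2&=s\theta q_1+q_2+(1-s)\theta\eta_1, \end{align*}
with $\zeta_1,\zeta_2$ fixed. For $0\le s\le1$ the matrix of coefficients of $q_1,q_2$ is positive definite. This gives the usual a priori bounds. It also forces the harmonic part of $q_i$ to remain $\eta_i$, so neither spinor vanishes during the homotopy. At $s=0$ we have two independent Seiberg-Witten systems, in the chambers given by the signs of $w_1$ and $w_2$.

The first chamber is the positive one, so $[R]=0$ unless $K'\in\cS$. If $K'\in\cS$ then $K'\cdot h\le M(h)$, which bounds $(\alpha+2\beta)\cdot h$ from above. So for small $\tau$, independent of $\beta$, the sign of $w_2$ is $-\theta$. This proves the formula in type II. In type I, \eqref{neg} gives $K''\cdot h<-M(h)$. Hence $\ssw^-(K'')=-f(-K'')=0$.
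\end{proof}

We now fix $\tau$ as in Lemmas~\ref{wall} and \ref{class}.

\section{Perturbations which ignore bubbles}

A locus with $[R]=0$ may well contain solutions, and it may lie on a level $\ell>0$. In this section we get rid of these solutions.

\subsection{Admissible perturbations}\label{adm} Let $P$ be a $\cG\times\TT$-equivariant map which assigns to each $c\in\cC_\ell$, for every $\ell\ge0$, a continuous element of $\cE_\ell$. We call $P$ {\em admissible} if:
\begin{itemize}
\item[(i)] $\|P(c)\|_{L^\infty}$ is uniformly bounded, and $P(c)=0$ if $\psi_1=0$ or $\psi_2=0$.
\item[(ii)] On each $\cC_\ell$ the map $P$ is smooth with values in $C^0$. Its derivatives are bounded on bounded sets, and its first derivative is compact.
\item[(iii)] If $c_n$ converges ideally to $c$, then $g_nP(c_n)\to P(c)$ in $L^p$.
\end{itemize}
By Proposition~\ref{compact}, any sequence of zeros of $\Phi+P$ has a subsequence which converges ideally to a zero. By Lemma~\ref{wall}, all these zeros lie in the sets $\cC^*_\ell$. The perturbation changes neither the index nor the determinant line.

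To construct admissible perturbations, fix $c^0=(A^0,b^0,\psi^0,z^0)\in\cC^*_{\ell_0}$, and let $c\in\cC_\ell$ be arbitrary. The real multiples of isomorphisms form a real rank four subbundle of $\mathrm{Hom}(E_{\ell_0},E_\ell)$. We norm it so that isomorphisms have length one. It carries the connection $\nabla$ induced by $A^0$ and $A$. Let $u=u(c)$ be the section which minimizes
\[ J_c(u)=\int_X|\nabla u|^2+|u\psi^0-\psi|^2. \]
Since $\psi^0\ne0$, Kato's inequality shows that the quadratic part of $J_c$ bounds $\|\,|u|\,\|^2_{W^{1,2}}$, with a constant independent of $c$. So the minimizer exists and is unique. The Euler-Lagrange operator $\nabla^*\nabla+|\psi^0|^2:W^{1,p}\to W^{-1,p}$ has index zero and no kernel, even if $A$ is merely continuous. Hence $u(c)\in W^{1,p}$ depends smoothly on $c$ with respect to the $C^0$ norm. Put
\[ \bar u=\frac{2u}{1+|u|^2},\qquad \delta(c)=J_c(u)+\int_X(1-|\bar u|^2)+\|b-b^0\|^2_{L^2}+|z-z^0|^2. \]
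Then $|\bar u|\le1$, and $\delta$ is nonnegative and $\cG$-invariant. Moreover $\delta(c)=0$ exactly when $u(c)$ is an isomorphism taking $c^0$ to $c$; in that case $\bar u=u$. If $\psi_i=0$ then
\[ \delta(c)\ge\int_X|u|^2|\psi_i^0|^2+1-|\bar u|^2, \]
which is bounded below by a positive constant depending only on $c^0$.

\begin{lem}\label{cont} If $c_n$ converges ideally to $c$, then $g_nu(c_n)\to u(c)$ in $L^2$ and $\delta(c_n)\to\delta(c)$.
\end{lem}

\begin{proof} Sections which vanish near $\Sigma$ are dense in $W^{1,2}$. For such a section $v$ we have $J_{c_n}(g_n^{-1}v)\to J_c(v)$. Thus $\limsup\min J_{c_n}\le\min J_c$.

It follows that the sections $g_nu(c_n)$ are bounded in $L^4(X)$ and in $W^{1,2}_{loc}(X\setminus\Sigma)$. So any subsequence has a further subsequence which converges to some $u'$, in $L^2(X)$ and weakly in $W^{1,2}_{loc}(X\setminus\Sigma)$. By lower semicontinuity, $J_c(u')\le\liminf\min J_{c_n}$. Since $u'\in L^4$ and $\nabla u'\in L^2$, the section $u'$ is in $W^{1,2}(X)$. Hence $u'=u(c)$, and the minima converge. The second term of $\delta$ converges because its integrand is bounded.
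\end{proof}

The map $\bar u$ takes $\cE_{\ell_0}$ to $\cE_\ell$ without increasing pointwise norms. It acts on spinors by multiplication, on $\su(E_{\ell_0})$ by $\xi\mapsto\bar u\xi\bar u^*$, and on the other components by the identity. Let $\chi:[0,\infty)\to[0,1]$ be a smooth function with $\chi(0)=1$ and support in $[0,1)$. For a continuous $v\in\cE_{\ell_0}$ and $\ve>0$, put
\begin{equation}\label{basic} \begin{aligned} \rho_\ve(c)&=\int_\TT\chi(\delta(tc)/\ve)\,dt,\\ P_\ve(c)&=\int_\TT\chi(\delta(tc)/\ve)\;t^{-1}\bigl(\bar u(tc)v\bigr)\,dt. \end{aligned} \end{equation}
Then $\|P_\ve(c)\|_{L^\infty}\le\rho_\ve(c)\|v\|_{L^\infty}$ and $\rho_\ve(c^0)>0$. For small $\ve$ the map $P_\ve$ is admissible. Indeed, (i) follows from the lower bound on $\delta$ above; (ii) holds because $P_\ve$ is smooth for the $C^0$ norm and $W^{1,p}\subset C^0$ is compact; and (iii) follows from Lemma~\ref{cont} by bounded convergence. The invariant function $\rho_\ve$ is smooth and continuous in the same senses.

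Suppose that $v$ is fixed by the stabilizer of $c^0$ in $\cG\times\TT$. Then $t^{-1}(\bar u(tc^0)v)=v$ whenever $\delta(tc^0)=0$. Since $\TT$ is compact, it follows that
\begin{equation}\label{dense} P_\ve(c^0)/\rho_\ve(c^0)\to v\qquad\text{uniformly as }\ve\to0. \end{equation}

\begin{lem}\label{trans} Let $P$ be admissible. There are admissible $P'$, arbitrarily small in $L^\infty$, with the following property. On every level, $\Phi+P+P'$ is transverse to zero on the free part of $\cB_\ell$, and its restriction to each locus is transverse to zero as a section of the invariant part of the target.
\end{lem}

\begin{proof} All the spaces involved are separable. So by \eqref{dense} there are countably many admissible $P_j$ whose values, at each point of each $\cC^*_\ell$, span a dense subspace of the part of $\cE_\ell$ fixed by the stabilizer. Rescale the $P_j$ so that for every bounded sequence $(s_j)$ the series $\sum s_jP_j$ converges uniformly, and converges with all derivatives on bounded subsets of each $\cC_\ell$. The sum is admissible. With $(s_j)\in\ell^1$ as a parameter, the universal section is transverse to zero on each of the countably many strata. Now apply the Sard-Smale theorem.
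\end{proof}

\subsection{Removing a locus}\label{removing} If $[R]=0$, the remaining obstructions to removing the zeros of $\Phi_R$ lie in finite groups. The equation $z^N=0$ serves to kill them.

\begin{lem}\label{obs} Let $Y$ be an oriented $n$-manifold and $V$ an oriented vector bundle over $Y$ of rank $r>n/2$. Let $s$ be a section with compact zero set whose Euler class in $H^r_c(Y;\Z)$ vanishes. Then there is an $N_0$ such that, for every multiple $N$ of $N_0$, the section $(s,z^N)$ of $V\oplus\C$ over $Y\times\C$ agrees outside a compact set with a nowhere vanishing continuous section.
\end{lem}

\begin{proof} Choose a compact codimension zero submanifold $Y_0$ which contains the zeros in its interior, and which is so large that the Euler class vanishes in $H^r(Y_0,\partial Y_0)$. We try to extend $(s,z)$ from the boundary of $Y_0\times D^2$ as a nowhere vanishing section. The primary obstruction is zero. The others lie in the groups
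\[ H^{i+1}\bigl(Y_0\times D^2,\partial;\pi_i(S^{r+1})\bigr),\qquad r+1<i\le n+1. \]
These homotopy groups are in the stable range and are finite, by Serre's theorem. The fiberwise map $(v,w)\mapsto(v,w^k)$ has degree $k$, so it acts on them as multiplication by $k$. Composing a partial extension with this map multiplies its obstruction class by $k$ and replaces $z$ by $z^k$ on the boundary. After finitely many such steps we obtain an extension of $(s,z^{N_0})$. One more composition gives any multiple of $N_0$.
\end{proof}

\begin{lem}\label{abel} Suppose that $[R]=0$. For all multiples $N$ of some $N_R$, there is an equivariant map $\pp$ on $\HH\times\C$ such that $(\Phi_R,z^N)+\pp$ has no zeros. The map $\pp$ takes values in continuous sections, it is bounded and continuous for the $C^0$ norms, and it vanishes when $\|\phi_1\|_{L^\infty}$ or $\|\phi_2\|_{L^\infty}$ is small.
\end{lem}

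\begin{proof} Write $\Phi_R=\cL+Q$, where $\cL=(d^+,d^+,D,D,0)$ is linear and Fredholm, and $Q$ has order zero. Let $\Omega_k\subset\HH$ be the set where $\|a\|_{L^\infty},\|b\|_{L^\infty}<k$ and $1/k<\|\phi_i\|_{L^\infty}<k$. Choose $k$ so that $\Omega_k$ contains the zeros of $\Phi_R$. Let $C=1+\sup_{\Omega_{3k}}\|Q\|_{L^\infty}$. The set
\[ \Theta=\{\xi\in\overline\Omega_{3k}:\|\cL\xi\|_{L^\infty}\le C\} \]
is compact in $C^0$. So for small $\ve\in(0,1)$, every $\xi\in\Theta$ with $\|\Phi_R(\xi)\|_{L^\infty}<\ve$ lies in $\Omega_k$.

On $\Theta$ the $C^0$ and $L^2$ topologies agree. Take a finite partition of unity on $\Theta$ made from $L^2$ bump functions, use it to combine smooth approximations of values of $Q$, and average over the torus. This gives a smooth equivariant map $Q'$, continuous for the $C^0$ norm, with $\|Q'\|_{L^\infty}\le C$ everywhere and $\|Q'-Q\|_{L^\infty}<\ve$ on $\Theta$. Its values lie in a finite-dimensional invariant space $V$ of smooth sections. Enlarge $V$ so that $V+\mathrm{im}\,\cL$ is the whole target and $\dim V$ is large.

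Let $\rho$ be an invariant $C^0$-continuous cutoff, equal to $1$ on $\Omega_{2k}$ and to $0$ outside $\Omega_{3k}$. For $0\le s\le1$, a zero of $\Phi_R+s\rho(Q'-Q)$ lies in $\Theta$, and hence in $\Omega_k$. For $s=1$ it also lies in the finite-dimensional space $V'=\cL^{-1}(V)$.

Let $Y$ be the quotient of $V'\cap\Omega_{2k}$ by the torus. Then $\cL+Q'$ is a section over $Y$ of the bundle defined by $V$. It has compact zero set, and its Euler class is dual to a class whose image in $H_*(\CPi\times\CPi)$ is $[R]$. Now $Y$ is homotopy equivalent to a product of two projective spaces, so its homology injects into $H_*(\CPi\times\CPi)$. Thus the Euler class vanishes. By Lemma~\ref{obs} there is an equivariant map $\gamma:V'\times\C\to V\oplus\C$, with compact support in $(V'\cap\Omega_{2k})\times\C$, such that $(\cL+Q',z^N)+\gamma$ has no zeros in that set.

Let $\Pi$ be the $L^2$ projection onto $V'$. Let $\rho'$ be an invariant $C^0$-continuous cutoff on $\HH$ which vanishes outside $\Omega_{2k}$ and equals $1$ on the projection of the support of $\gamma$. Put
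\[ \pp(\xi,z)=\bigl(\rho(\xi)(Q'-Q)(\xi),\,0\bigr)+\rho'(\xi)\,\gamma(\Pi\xi,z). \]
There are no zeros with $\xi\notin\Omega_{2k}$, by the previous discussion. A zero with $\xi\in\Omega_{2k}$ would have $\cL\xi\in V$, so $\xi\in V'$, and it would be a zero of $(\cL+Q',z^N)+\gamma$.
\end{proof}

\begin{prop}\label{remove} There are an integer $N$ and an admissible $P$ such that $\Phi+P$ has no zeros on any locus with $[R]=0$, and is transverse in the sense of Lemma~\ref{trans}.
\end{prop}

\begin{proof} The energy bound of Proposition~\ref{compact} bounds $\beta$, so each $\cK_C$ meets only finitely many loci. On each of them $\cK_C$ is bounded in $W^{1,p}$ in Coulomb gauge, and so is compact in $C^0$ modulo $\cG$.

In particular only finitely many loci with $[R]=0$ contain zeros of $\Phi_R$. Apply Lemma~\ref{abel} to these, with a common $N$, and put $\pp=0$ on the other loci with $[R]=0$. This defines a $\cG\times\TT$-equivariant map $\pp$ on the union of all loci with $[R]=0$. Let $C=\sup\|\pp\|_{L^\infty}$, and let $\cR$ be the intersection of this union with $\cK_{C+1}$. By compactness and weak lower semicontinuity of the norm, there is an $\ve_1>0$ such that
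\[ \|\Phi+\pp\|_{L^p}\ge3\ve_1\quad\text{on }\cR. \]

Let $Z$ be the $C^0$ closure of the subset of $\cR$ where $\pp\ne0$. It is compact modulo $\cG$, and both spinors are nonzero on it. For $c^0\in Z$ form \eqref{basic} with $v=\pp(c^0)$. We claim that if $\ve$ is small, then
\[ \|\bar u(c)v-\pp(c)\|_{L^p}\le\ve_1\qquad\text{for all } c\in\cR\text{ with }\delta(c)<\ve. \]
If not, there are counterexamples $c_n$ with $\delta(c_n)\to0$. After passing to a subsequence and applying elements of $\cG$, they converge in $C^0$ to some $c$ with $\delta(c)=0$. Then $\bar u(c)v=\pp(c)$ by equivariance, which contradicts continuity. This proves the claim. Averaging over $\TT$ gives $\|P_\ve-\rho_\ve\pp\|_{L^p}\le\ve_1\rho_\ve$ on $\cR$.

Choose finitely many of these pairs $(\rho_j,P_j)$ so that $\sum\rho_j\ge s_0>0$ on $Z$. Let $\vartheta$ be a smooth positive function on $[0,\infty)$ with $\vartheta(s)\ge s$, and with $\vartheta(s)=s$ for $s\ge s_0$. Then
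\[ P_0=\frac{\sum P_j}{\vartheta(\sum\rho_j)} \]
is admissible. It satisfies $\|P_0\|_{L^\infty}\le C$ everywhere and $\|P_0-\pp\|_{L^p}\le\ve_1$ on $\cR$.

Finally, use Lemma~\ref{trans} to choose $P'$ with $\|P'\|_{L^\infty}\le1$ and $\|P'\|_{L^p}\le\ve_1$, and let $P=P_0+P'$. Every zero of $\Phi+P$ lies in $\cK_{C+1}$, while $\|\Phi+P\|_{L^p}\ge\ve_1$ on $\cR$.
\end{proof}

\section{A quadratic relation}

\begin{thm}\label{rel} Let $F$ be a face, let $K_1,K_2\in F$ and $\alpha\in\G$, and define $\kappa$ and $\nu$ by \eqref{kn}. Put
\[ B=\{\beta\in\G:\ K_1+2\beta\in F,\ \ K_2-2\beta\in F,\ \ \beta^2+\alpha\cdot\beta\ge0\}. \]
Suppose that $\nu>0$, and that every $\beta\in B$ satisfies
\[ \beta^2+\alpha\cdot\beta=0,\qquad d(K_1+2\beta)=d(K_1),\qquad d(K_2-2\beta)=d(K_2). \]
Then $B$ is finite, and
\[ \sum_{\beta\in B}(-1)^{\beta^2}f(K_1+2\beta)\,f(K_2-2\beta)=0. \]
\end{thm}

\begin{proof} Let $U$ be a forward class which defines $F$. It is orthogonal to differences of elements of $F$, and $U\cdot h>0$. So subtracting a large multiple of $U$ from $\alpha$ does not affect the statement, and it arranges \eqref{neg}. We may now use the constructions of the last two sections.

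If $K_1+2\beta$ and $K_2-2\beta$ are both in $\cS$, then by pairing with $U$ we see that both are in $F$. So by Lemma~\ref{class}, the loci with $[R]\ne0$ are exactly the type II loci with $\beta\in B$. They all lie on level $0$. They contain zeros of $\Phi$, so there are only finitely many of them. On each of them the equation has index $0$.

Take $N$ and $P$ from Proposition~\ref{remove}. On a level $\ell>0$ the section $\Phi+P$ has no zeros fixed by $S$. It has no other zeros there either, by transversality and \eqref{index}. Hence a sequence of zeros on level $0$ cannot bubble. A subsequence converges weakly in $W^{1,p}$ modulo gauge, and then strongly, by the elliptic estimate in Coulomb gauge relative to the limit. So the zero set $\cM\subset\cB_0$ is compact. It has finitely many fixed points, and their complement is a surface on which $S$ acts freely. We orient the determinant line by the splitting with $\beta=0$, the homology orientation for $b$, and the complex orientations of the remaining factors.

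At a fixed point $c\in\cM$, the stabilizer consists of the elements
\[ \bigl(\mathrm{diag}(\omega,\omega^{-1}),\ \omega^{-1},\ \omega\bigr)\in\cG\times\TT. \]
The invariant part of the linearization is an isomorphism. On the complementary part the stabilizer acts as follows:
\begin{itemize}
\item by $\omega^2$ on forms with values in $\mathrm{Hom}(L'',L')$, and on sections of $W_2^\pm\otimes L'$;
\item by $\omega^{-2}$ on sections of $W_1^\pm\otimes L''$, and on $\C^{\nu-1}$.
\end{itemize}
Conjugate the complex structure on the summands of the second kind. The complementary part of the linearization is then complex linear, $S$ acts on it by scalar multiplication, and its complex index is $1$ by \eqref{index}. Let $\mathrm{sign}(c)=\pm1$ compare the resulting complex orientation of the determinant line with the global one.

Near $c$, the set $\cM$ is the zero set of an equivariant Kuranishi map from a neighborhood of $0$ in $\C^{j+1}$ to $\C^j$, for some $j$. The zeros on a small generic sphere, modulo $S$, are the zeros of a section of $\mathcal O(1)^{\oplus j}$ over $\mathbf{CP}^j$. With the complex orientation their signed count is $1$. After small neighborhoods of the fixed points are removed, $\cM/S$ is a compact oriented $1$-manifold. Counting its boundary points gives
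\begin{equation}\label{count} \sum_c\mathrm{sign}(c)=0. \end{equation}

It remains to evaluate this sum on the locus $R$ belonging to $\beta\in B$. The homotopy $\Phi+sP$, $0\le s\le1$, has compact zero set on $R$, and both spinors remain nonzero on that set. So by Lemma~\ref{class} the signed count of zeros, for the orientation used there, is
\[ N\binom{\kappa}{d(K_1)/2}\,f(K_1+2\beta)\,f(K_2-2\beta). \]
Up to a sign independent of $\beta$, that orientation differs from the one in \eqref{count} by two factors. The first is Donaldson's sign $(-1)^{\beta^2}$. The second comes from conjugating the Dirac operator on $W_1\otimes L''$, and is the parity of
\[ \ind(K_1-2\alpha-2\beta)-\ind(K_1-2\alpha)=\tfrac12(\beta^2-\beta\cdot K_1)+\alpha\cdot\beta. \]
This number is zero, since the hypotheses give $\beta\cdot K_1=\alpha\cdot\beta=-\beta^2$. So \eqref{count} is a nonzero multiple of the asserted relation.
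\end{proof}

\section{The Seiberg-Witten invariants of manifolds with $b^+=1$}

From here on we use only \eqref{sym}, Theorem~\ref{rel}, and the geometry of the lattice $\G$. We call classes $e_1,\dots,e_r$ {\em orthonormal} if $e_i\cdot e_j=-\delta_{ij}$.

\begin{lem}\label{dim} If $H\in\cP$ and $K\in F_H$, then $d(K)=0$.
\end{lem}

\begin{proof} Suppose that $d(K)>0$. Apply Theorem~\ref{rel} with $K_1=K_2=K$ and $\alpha=0$, so that $\nu=d(K)$. Every $\beta\in B$ is orthogonal to $H$ and has $\beta^2\ge0$. So $B=\{0\}$, and $f(K)^2=0$. This is a contradiction.
\end{proof}

\begin{prop}\label{cube} For each $H\in\cP$ there are orthonormal classes $e_1,\dots,e_r\in\G$, and a class $K_0\in\G$ orthogonal to them, such that
\[ F_H=\{K_0\pm e_1\pm\dots\pm e_r\}. \]
\end{prop}

\begin{proof} By Lemma~\ref{dim}, the points of $F_H$ lie on a sphere in an affine space on which the form is negative definite. So they are exactly the vertices of their convex hull. Let $K_1,K_2$ span an edge. By \S\ref{faces}, $\{K_1,K_2\}=F_{H'}$ for some $H'$ near $H$. Write $K_2-K_1=2je$, with $e$ primitive and $j\ge1$. Choose $\alpha$ with $\alpha\cdot e=1$, so that $\nu=j>0$.

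The only candidates for $B$ are $\beta=0$ and $\beta=je$. For the latter, $\beta^2+\alpha\cdot\beta=j^2e^2+j$. This is negative unless $j=1$ and $e^2=-1$. If it were negative, Theorem~\ref{rel} would give $f(K_1)f(K_2)=0$. Hence $K_2-K_1=2e$ with $e^2=-1$. Since $K_1^2=K_2^2$, we also have $K_1\cdot e=1$ and $K_2\cdot e=-1$.

In a negative definite lattice, two vectors of square $-1$ are orthogonal unless they agree up to sign. So the edge directions are $\pm e_1,\dots,\pm e_r$, with the $e_i$ orthonormal. The number $K\cdot e_i$ is $\pm1$ at the ends of any edge parallel to $e_i$, and it is constant along the other edges. The edge graph is connected, so $F_H$ is contained in a cube $\{K_0\pm e_1\pm\dots\pm e_r\}$ of the stated kind. The convex hull has dimension $r$, so each vertex meets at least $r$ edges. Therefore $F_H$ is the whole cube.
\end{proof}

Choose $H$ so that $r$ is as large as possible. Let $\G_0$ be the orthogonal complement of the $e_i$. It is unimodular of signature $(1,m-r)$, the class $K_0$ is characteristic in it, and
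\[ K_0^2=9-(m-r). \]
Write a characteristic class as $K=\bar K+\sum k_ie_i$, with $\bar K\in\G_0$. The $k_i$ are odd, and the condition $d(K)\ge0$ reads
\begin{equation}\label{bar} \bar K^2\ge K_0^2+\sum(k_i^2-1). \end{equation}

\begin{lem}\label{top} If $K\in\cS$, then $K_0-\bar K$ is forward.
\end{lem}

\begin{proof} Consider the set of $H'\in\cP\cap(\G_0\otimes\R)$ for which $F_{H'}\supset F_H$. It is closed, and it contains $H$. For $H'$ in this set, $F_{H'}=F_H$ by the maximality of $r$. If $H''\in\G_0\otimes\R$ is near $H'$, then $F_{H''}$ is the subset of $F_H$ on which $H''$ is largest, and this is all of $F_H$. So the set is also open, and it is the whole cone $\cP\cap(\G_0\otimes\R)$. Thus $(K_0-\bar K)\cdot H'\ge0$ for all $H'$ in this cone, which proves the lemma.
\end{proof}

We can now state the classification. In the group ring of $\G$, put $y_i=\exp(e_i)$.

\begin{thm}\label{main} Let $X$ be a closed oriented smooth $4$-manifold with $H_1(X;\Z)=0$ and $b^+=1$. There are orthonormal classes $e_1,\dots,e_r$, with orthogonal complement $\G_0$, and a characteristic class $K_0\in\G_0$ with $K_0^2=9-b^-+r$, such that one of the following holds.
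\begin{itemize}
\item[(R)] The pair $(\G_0,K_0)$ is the intersection lattice and canonical class of $\CP$ or of $S^2\times S^2$, and $\ssw_{X,H}=0$ for $H=-K_0$. Thus $X$ has the Seiberg-Witten invariants of a rational surface.

\smallskip
\item[(E)] The lattice $\G_0$ has signature $(1,9)$, and $K_0$ is a nonnegative multiple of a primitive forward class $T\in\G_0$ with $T^2=0$. For $d(K)\ge0$, we have $\ssw^+(K)=0$ if $K\cdot T>0$, and $\ssw^+(K)=1$ if $K\cdot T<0$. With $t=\exp(T)$,
\[ (t-t^{-1})\sum_{K\cdot T=0}\ssw^+(K)\exp(K)=\Delta(t^2)\prod_{i=1}^r\bigl(P_i(t)\,y_i+P_i(t^{-1})\,y_i^{-1}\bigr). \]
Here $\Delta$ and the $P_i$ are integral Laurent polynomials with value $1$ at $t=1$, and $\Delta$ is symmetric.

\smallskip
\item[(G)] The class $K_0$ is forward, and $K_0^2>0$. There are nonzero integers $n,a_i,b_i$ such that, for $H=K_0$,
\begin{multline*} \sum_K\ssw_{X,H}(K)\exp(K)=n\exp(K_0)\prod_{i=1}^r(a_iy_i+b_iy_i^{-1})\\ -\,n\exp(-K_0)\prod_{i=1}^r(a_iy_i^{-1}+b_iy_i). \end{multline*}
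\end{itemize}
\end{thm}

\begin{proof} We use the classes chosen before Lemma~\ref{top}.

{\em Suppose that $K_0$ is not forward.} Let $U\in\G_0$ be a primitive forward class with $U^2=0$. There is a characteristic class $\bar K\in\G_0$ with $\bar K\cdot U=2$. By adding a multiple of $2U$ we may make $\bar K^2\ge K_0^2$. By \eqref{sym}, one of $\pm(\bar K+\sum e_i)$ lies in $\cS$. So Lemma~\ref{top} gives
\[ K_0\cdot U\ge-2. \]
If $\G_0$ has rank at least $3$, its rational null rays are dense in the sphere of forward null rays. The class $K_0$ is negative on a nonempty open part of this sphere. So there are infinitely many primitive $U$ whose rays lie in a compact subset of that part, and on these $K_0\cdot U$ is unbounded below. This is impossible.

If $\G_0$ is odd of rank $2$, then $K_0^2=8$ forces $K_0=(-3,\pm1)$ in a diagonal basis. Then $K_0\cdot U=-4$ for one of $U=(1,\pm1)$, which is also impossible. The remaining cases are rank $1$ with $K_0=-3$, and the even lattice of rank $2$ with $K_0=(-2,-2)$.

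In these two cases $H=-K_0$ lies in $\cP$, and $M(H)=-K_0^2<0$ by Lemma~\ref{top}. So $f$ vanishes when $K\cdot H\ge0$. By \eqref{sym}, $H$ lies on no wall and $\ssw_{X,H}=0$. The $r$-fold blowup of $\CP$ or $S^2\times S^2$ has metrics of positive scalar curvature with period points tending to $H$, so it has the same invariants. This is (R).

\smallskip
{\em Suppose that $K_0$ is forward and $K_0^2>0$.} Let $K\in\cS$ have $K\cdot K_0\ge0$. By \eqref{bar}, $\bar K$ lies in $\cP$ and $\bar K^2\ge K_0^2$. By Lemma~\ref{top}, $K_0=\bar K+v$ with $v$ forward. Since $K_0^2=\bar K^2+2\bar K\cdot v+v^2$, we get $v=0$. Then \eqref{bar} gives $k_i=\pm1$. So for $H=K_0$, the support of $\ssw_{X,H}$ consists of the cube $F=\{K_0\pm e_1\pm\dots\pm e_r\}$ and its negative. For $\ve\in\{\pm1\}^r$, put
\[ A_\ve=f\bigl(K_0+\textstyle\sum\ve_ie_i\bigr)\ne0. \]

\smallskip
{\em Suppose that $K_0$ is forward and $K_0^2=0$.} Then $m-r=9$. Write $K_0=j_0T$ as in (E); if $K_0=0$, let $T$ be any primitive forward null class in $\G_0$. By Lemma~\ref{top}, $K\cdot T\le0$ on $\cS$. Together with \eqref{sym}, this gives the values of $f$ when $K\cdot T\ne0$. If $K\cdot T=0$ and $d(K)\ge0$, then \eqref{bar} forces $\bar K=jT$ with $j\equiv j_0\pmod2$, and $k_i=\pm1$. In particular $d(K)=0$. Let $F$ be the face defined by $T$, and put
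\[ A_\ve=\sum_jf\bigl(jT+\textstyle\sum\ve_ie_i\bigr)\,t^j\in\Z((t^{-1})). \]
This series is nonzero, with leading term in degree $j_0$.

\smallskip
In the last two cases we claim that
\begin{equation}\label{square} A_{++}A_{--}=A_{+-}A_{-+}, \end{equation}
where two of the signs $\ve_i$ are displayed and the others are held fixed. We treat both cases at once by putting $T=0$ in the first. Consider one coefficient in \eqref{square}. If no pair of elements of $F$ contributes to it, there is nothing to prove. Otherwise let $K_1,K_2$ be such a pair. Then
\[ K_2-K_1=2(jT+e+e'), \]
where $e$ and $e'$ are, up to sign, the two chosen classes, and $K_1\cdot e=K_1\cdot e'=1$. Take $\alpha=-e-e'$, so that $\nu=2$. If $K_1+2\beta$ and $K_2-2\beta$ lie in $F$, then $\beta$ is one of $0,e,e',e+e'$ plus a multiple of $T$. So $\beta^2+\alpha\cdot\beta=0$, and Theorem~\ref{rel} applies. The four kinds of $\beta$ occur with signs $+,-,-,+$. The resulting relation says that our coefficient of $2(A_{++}A_{--}-A_{+-}A_{-+})$ vanishes. This proves \eqref{square}.

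It follows that the ratio $R_i=A_{\ve_i=+}/A_{\ve_i=-}$ does not depend on the other signs. If $K_0^2>0$, write $R_i=a_i/b_i$ in lowest terms. Then $A_\ve$ is a constant $n$ times the coefficient of $\prod y_i^{\ve_i}$ in $\prod(a_iy_i+b_iy_i^{-1})$. These coefficients have no common factor, so $n$ is an integer. Conjugation symmetry now gives (G).

If $K_0^2=0$, put $\hat A_\ve=(t-t^{-1})A_\ve$. By \eqref{sym}, the coefficients of $A_\ve$ in degrees $j\equiv j_0\pmod 2$ equal $1$ for $j\ll0$. So $\hat A_\ve$ is a Laurent polynomial with $\hat A_\ve(1)=1$. Also by \eqref{sym}, $\hat A_{-\ve}(t^{-1})=\hat A_\ve(t)$. Hence
\[ R_i\in\Q(t^2),\qquad R_i(1)=1,\qquad R_i(t^{-1})=R_i(t)^{-1}. \]
Write $R_i$ in lowest terms over $\Z[t^{\pm2}]$, and multiply numerator and denominator by a suitable power of $t$. This gives $R_i=P_i(t)/P_i(t^{-1})$, where $P_i(t)$ and $P_i(t^{-1})$ are coprime and the exponents of $P_i$ all have the same parity.

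The quotient $\hat A_\ve/\prod P_i(t^{\ve_i})$ is independent of $\ve$, and it is symmetric. It is an integral Laurent polynomial, because the denominators have no common factor. Evaluating at $t=1$ shows that, after changes of sign, it and all the $P_i$ have value $1$ there. Its exponents all have the same parity. They cannot be odd, since its value at $1$ would then be even. So it has the form $\Delta(t^2)$, and (E) holds.
\end{proof}

\section{Manifolds with $b^-\le9$}

In this range the Seiberg-Witten invariant has no chambers, and case (E) requires $b^-=9$ and $r=0$.

\begin{thm}\label{small} Let $X$ be as in Theorem~\ref{main}.
\begin{itemize}
\item[(a)] If $b^-\le8$, then $\ssw_X$ is either zero or given by {\rm(G)}. In the latter case the basic classes are precisely $\pm K_0\pm e_1\pm\dots\pm e_r$, with $r\le b^-$. Up to isometry of the lattice, only finitely many sets of basic classes occur.
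\item[(b)] If $b^-=9$, then $\ssw_X$ is either given by {\rm(G)} with $r\ge1$, or given by the same formula as the invariant of the knot surgery manifold $E(1)_J$ for some knot $J$, with $T$ in place of the fiber class.
\end{itemize}
\end{thm}

\begin{proof} For (a), there are finitely many possibilities for $\G_0$, and each has finitely many orbits of vectors of a given positive square. For (b), every symmetric integral Laurent polynomial with $\Delta(1)=1$ is the Alexander polynomial of a knot $J$. The formula in (E), with $r=0$, is then the knot surgery formula for $E(1)_J$ \cite{FS1}. The zero invariant corresponds to the unknot.
\end{proof}

So the contrast noted in the introduction is forced. Any infinite family with a fixed $b^-\le8$ which is distinguished by Seiberg-Witten invariants contains an infinite subfamily whose members have the same basic classes and differ only in their multiplicities. The manifolds of \cite{FS2} show that the multiplicities can be unbounded. On a manifold homeomorphic to $S^2\times S^2$ or $\CP$ we must have $r=0$, and the whole invariant is a single integer.

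\section{Kodaira dimension}

For arbitrary $b^-$, the three cases of Theorem~\ref{main} are mutually exclusive. In case (R) the function $M$ takes negative values, while in the other two cases
\begin{equation}\label{supp} M(H)=H\cdot K_0+\sum|H\cdot e_i|\ \ge\ 0\qquad\text{for all } H\in\cP. \end{equation}
To see this, note that the right side is attained on the cube. If $K\in\cS$ has $\bar K$ forward, then $k_i=\pm1$, and Lemma~\ref{top} shows that $K\cdot H$ is no larger. Otherwise $-\bar K$ is forward, and \eqref{bar} gives $\bar K^2\ge\sum(|k_i|-1)^2$. The component $\bar H$ of $H$ in $\G_0\otimes\R$ has $\bar H^2>\sum(H\cdot e_i)^2$. The Cauchy-Schwarz inequality and its Lorentzian reverse then give $K\cdot H\le\sum|H\cdot e_i|$.

By \eqref{supp}, in cases (E) and (G) the class $K_0$ and the set $\{\pm e_i\}$ are determined by the smooth structure and the choice of $\cP$. So every smooth $X$ as above has a Kodaira dimension. It is $-\infty$ in case (R); it is $0$ or $1$ in case (E), according as $K_0$ is zero or not; and it is $2$ in case (G). Several familiar properties of algebraic surfaces now hold for all smooth structures.

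\begin{cor} Let $X$ be as in Theorem~\ref{main}.
\begin{itemize}
\item[(a)] If $X$ has a metric of positive scalar curvature, then it is in case {\rm(R)}.
\item[(b)] In case {\rm(G)}, the orientation-preserving diffeomorphisms of $X$ act on $\G$ through a finite group. In case {\rm(E)} with $K_0\ne0$, they preserve $\pm T$.
\item[(c)] In cases {\rm(E)} and {\rm(G)}, every smoothly embedded sphere of square $-1$ represents one of the classes $\pm e_i$.
\end{itemize}
\end{cor}

\begin{proof} For a metric of positive scalar curvature with period point $H$, all small perturbations of the equations have no solutions. So $M(H)<0$, which gives (a). A diffeomorphism preserves $\pm K_0$, and the stabilizer of a class of positive square is finite. This gives (b).

For (c), let $e$ be the class of the sphere. Reflection in $e$ is induced by a diffeomorphism which preserves $\cP$. So it fixes $K_0$, whence $K_0\cdot e=0$, and it permutes the $\pm e_i$. Since $K_0+\sum e_i$ is characteristic, $e\cdot e_i\ne0$ for some $i$. The reflection is the identity mod $2$, so it takes $e_i$ to $-e_i$. Hence $e=\pm e_i$.
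\end{proof}

Theorem~\ref{main} restricts the invariants, and we do not claim that every function it allows is realized. A true blowup has $a_i=b_i$ in (G) and $P_i=1$ in (E). We do not know whether unequal multiplicities occur, or whether the $e_i$ are always represented by spheres. Nor do we know whether (G) occurs with $K_0^2=9$. For $r=0$ this last question asks whether Seiberg-Witten invariants can detect an exotic homology $\CP$.

\end{document}
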